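# Weakly Self Avoiding Walks in Four Dimensions: Logarithmic Corrections to All Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the partition function and the mean squared end-to-end distance of weakly self-avoiding walks of fixed length on $\mathbb Z^4$ have complete asymptotic expansions in inverse powers of the logarithm of the length. All coefficients are universal and are those of renormalized perturbation theory. One non-universal scale serves both quantities. The proof uses decimation along the chain.

## 1 Introduction

Self avoiding walks (SAW's) in four dimensions offer a sharp test of renormalization theory, since their effective coupling tends to zero for long chains [1]. With $\ell=\ln(N/a)$, Duplantier [2] predicted for $N$-step walks

$$R_N^2/N=r\,\ell^{1/4}\Big[1-\frac{17\ln(4\ell)+31}{64\,\ell}+\dots\Big],\tag{1}$$

$$C_N/\mu^N=c\,\ell^{1/4}\Big[1-\frac{17\ln(4\ell)-3}{64\,\ell}+\dots\Big].\tag{2}$$

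The scale $a$ should be the same in both formulas, and the brackets should be universal.

Simulations have not settled this. Grassberger, Hegger and Schäfer [3] found that the leading powers fail for $N\le4000$, and that (1) and (2) cannot be fitted with a common $a$. They did obtain agreement with the flow equations of direct renormalization [4], after a Padé resummation. Clisby [5] reached $N=10^9$ and estimated the exponent as $0.2516(14)$, but his values of $a$ still depended on the observable and on the fit.

Rigorous work has dealt with weak repulsion. Iagolnitzer and Magnen [6] controlled correlation functions of the Edwards model at the critical point. For the weakly self-avoiding walk on $\mathbb Z^4$, Bauerschmidt, Brydges and Slade [7] obtained the leading logarithm of the susceptibility, and ref. [8] that of the correlation lengths of finite order. All these results concern generating functions. At fixed length, Brydges and Imbrie [9] found the end-to-end distance on a hierarchical lattice, with a relative error as large as the correction shown in (1). We know of no proof of the correction terms at fixed length.

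Here we obtain all of them. Let $\omega$ be an irreducible continuous-time random walk on $\mathbb Z^4$ with jumps of bounded range, each coordinate having variance $t$ at time $t$. Let $V\ge0$ have finite support and sum 1. Both the jump rates and $V$ are to have hypercubic symmetry. Put

$$c_t=E\exp\Big(-g\iint_{0<\tau<\tau'<t}V(\omega_\tau-\omega_{\tau'})\,d\tau\,d\tau'\Big).\tag{3}$$

We write $P_t,E_t$ for the normalized weight and its expectation, and $R_t^2=\frac14E_t|\omega_t|^2$. Nearest neighbor jumps with $V=\delta_0$ give the model of [7,8], up to units.

**Theorem.** *There are polynomials $A_j,B_j$ of degree at most $j$, independent of the walk, of $V$ and of $g$, with the following property. For each walk and $V$, and all sufficiently small $g>0$, there are $\mu,a,r,c>0$ such that for every $\nu$, as $\ell=\ln(t/a)\to\infty$,*

$$R_t^2/t=r\,\ell^{1/4}\Big[1+\sum_{j=1}^\nu\frac{A_j(\ln\ell)}{\ell^{j}}+o(\ell^{-\nu})\Big],\tag{4}$$

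$$c_t/\mu^t=c\,\ell^{1/4}\Big[1+\sum_{j=1}^\nu\frac{B_j(\ln\ell)}{\ell^{j}}+o(\ell^{-\nu})\Big].\tag{5}$$

*Moreover, let*

$$\sigma_0(t)=\log_2\frac{R_{2t}^2}{2R_t^2},\qquad \sigma_1(t)=\log_2\frac{c_{2t}}{\mu^tc_t}.\tag{6}$$

*Then $\sigma_1(t)$ and $\sigma_0(2t)$ have asymptotic power series in $\sigma_0(t)$ with universal coefficients. All these series are given by the renormalized perturbation theory of the Edwards model, in the sense of Lemma 5.*

The bound on $g$ does not depend on $\nu$. The quantities (6) are the finite differences measured in [3]. We compute the one-loop coefficients, which the proof needs, and take the two-loop coefficients from [2]. With these, (4) and (5) begin exactly as (1) and (2), and

$$\begin{aligned}\sigma_1&=\sigma_0-\tfrac{17}{2}\sigma_0^2+O(\sigma_0^3),\\ \sigma_0(2t)&=\sigma_0-4\ln2\;\sigma_0^2+(17\ln2+16\ln^22)\,\sigma_0^3+O(\sigma_0^4).\end{aligned}\tag{7}$$

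Decimation along the chain is a heuristic method familiar from de Gennes' book [1]. Mayer expansions and the separation of marginal from irrelevant terms [10] are standard, and forgetting the start of a path scale by scale is an idea from the theory of non-intersecting random walks [11]. The main problem is that decimation generates interactions among arbitrarily many blocks. We keep finitely many of them and bound the others directly, using that the interaction is repulsive.

Section 2 sets up the decimation, and secs. 3 and 4 contain the direct bounds. The flow is analysed in sec. 5 and integrated in sec. 6. Limitations are discussed in sec. 7.

## 2 Decimation along the Chain

For two pieces of path placed in $\mathbb Z^4$ we put

$$J=\exp\Big(-g\iint V(\omega_\tau-\omega'_{\tau'})\Big),\qquad U=1-J\le g\iint V .$$

Deleting a set of interacting pairs of times changes $J$ by at most the $U$ of that set. The mean of $J$ for two independent chains with a common end is $q_t=c_{2t}/c_t^2$.

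Let $p_t$ be the law of $\omega_t$ under $P_t$, and $p_t^0$ the same law at $g=0$. For $p^0_t$ and its differences we use the usual local limit estimates [12].

A *diagram* $X$ consists of $N$ blocks of duration $t$, joined end to start into $s$ *strands*, together with a graph $\Gamma$ on the blocks. Every pair of consecutive blocks is an edge of $\Gamma$, called a *junction*. Let $x$ denote the $N+s$ endpoints. Let $\langle\,\cdot\,;x\rangle$ be the sum over paths with these endpoints, the blocks being weighted independently by $P_t$.

Put $f_e=J_e/q_t-1$ for junctions and $f_e=J_e-1$ for other edges. The *kernel* of $X$ is

$$k_X(x)=\sum_{G}\Big\langle\prod_{e\in G}f_e\,;x\Big\rangle,\tag{8}$$

where $G$ runs over the connected spanning subgraphs of $\Gamma$. The full weight is a sum over partitions $\pi$ of the blocks into clusters:

$$w_X=\Big\langle\prod_{e\in\Gamma}(1+f_e);x\Big\rangle=\sum_\pi\prod_{B\in\pi}k_B .\tag{9}$$

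With $R=R_t$, and with $x$ summed modulo translations, we use the norms

$$\|k\|_{p,b}^p=R^{-4(N+s-1)}\sum_x|R^{4N}k(x)|^p\,(1+\operatorname{diam}x/R)^{bp}.\tag{10}$$

The *mass* of $k$ is $R^{-4(s-1)}\sum_xk(x)$. Three diagrams are special.

- The *single block* has kernel $p_t$, of mass 1 and covariance $R^2$ times the identity.
- The *junction*, consisting of two consecutive blocks, has mass 0.
- The *pair* consists of two strands of one block each. We call its mass $-u_t$.

Thus $u_t$ is the excluded volume of two chains in units of $R^4$. It will be our running coupling. The free family $k^0$ equals $p^0_{R^2}$ for the single block and vanishes otherwise.

Now take a diagram $Y$ with $N$ blocks of duration $Lt$, and split each block into $L$ sub-blocks. Two sub-blocks interact if their parents coincide or interact. Grouping the terms of (9) into connected components gives the exact recursion

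$$k'_Y=Z^{-N}\sum_{\pi,\mathcal E}\zeta^{|\mathcal E|}\sum_{\text{internal endpoints}}\ \prod_{B\in\pi}k_B .\tag{11}$$

Here $\pi$ partitions the sub-blocks, $\mathcal E$ is a set of junctions of $Y$, and $\pi$ and $\mathcal E$ together must connect $Y$. The constants are

$$Z=\frac{c_{Lt}}{c_t^Lq_t^{L-1}},\qquad 1+\zeta=\frac{q_t}{q_{Lt}} .$$

They are also determined by requiring the masses of the new single block and junction to be 1 and 0.

Each term of (11) obeys

$$\Big\|\sum_{\rm internal}\prod_Bk_B\Big\|_{p,b}\le C\prod_B\|k_B\|_{p_B,b'}\qquad\text{if }\sum_B1/p_B\le1/p,\tag{12}$$

where $b'$ depends only on $b$ and the diagram. To see this, apply Hölder's inequality on the region where the total diameter is about $2^jR$. Volume factors cost $2^{Cj}$. By connectedness some cluster has diameter at least $c2^jR$, which gains $2^{-b'j}$.

Hölder's inequality also gives

$$\|k\|_{p,b}\le\|k\|_{1,0}^{1-\eta}\,\|k\|_{2,b/\eta}^{\eta},\qquad 1/p=1-\eta/2 .\tag{13}$$

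So if all factors in (12) are bounded in all norms with $p<\infty$, any one of them may be estimated by $\|\cdot\|_{1,0}^{1-\eta}$ in a bound for $\|\cdot\|_{1,b}$.

## 3 Cutting the Chain and Loss of Memory

Put

$$z=z(t)=\frac{g}{1+\beta g\ln\max(t,1)},\qquad\beta=1/\pi^2 .\tag{14}$$

We shall prove by induction on $T$ that, for a suitable constant $A$ and all $t\le T$:

- **(H1)** The numbers $q_t(g/z)^{1/4}$, $(R_t^2/t)(z/g)^{1/4}$ and, for $t\ge1$, $u_t/z$ lie in $[\frac12,2]$.
- **(H2)** $\|p_t-p^0_{R_t^2}\|_{\ell^1}\le Az$ and $R_t\ge1.4\,R_{t/2}$.
- **(H3)** Deleting all interactions between times more than $t/4$ apart multiplies $c_t$ by at most $1+Az$.

In secs. 3 and 4 we assume these statements and consider lengths up to $T/128$. Constants may depend on $A$ and on the integers introduced along the way, and $z$ is taken small in terms of them.

By (H1),

$$R_t^2\ge t/2,\qquad gt^2/R_t^4\le4z^{1/2}.\tag{15}$$

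Also, for fixed $M$, both $z(t)$ and $R_t^2/t$ vary by bounded factors over $z(n)^Mn\le t\le n$.

**Lemma 1.** *Let $\Lambda=Cz(n)^{-0.26}$.*

*(a) For $m\le n$ we have $c_mc_{n-m}\le\Lambda c_n$. Hence cutting a chain, i.e. bounding $P_n$ by $P_m\otimes P_{n-m}$, costs a factor $\Lambda$.*

*(b) We have $\sup p_n\le C\Lambda R_n^{-4}$. For $n\ge1$, also $P_n(\operatorname{diam}\omega>yR_n)\le C\Lambda^2e^{-cy}$.*

*(c) Consider a path made of boundedly many independent chains of length at most $n$. The mean of $U$ between an interval of duration $m$ and all times at distance at least $m_+$ from it is at most $C\Lambda^5m/m_+$.*

*(d) Restrict the interaction across a time $\theta$ to pairs of times that are both within $m\le n$ of $\theta$. The total weight then increases by at most $C\Lambda^2z(m)(1+\ln(n/m))\,c_n$.*

*Proof.* (a) Let $h(t)=\ln c_t-\lambda t$, with $\lambda$ fixed by $h(128n)=0$, and let $S=\frac14\ln(g/z(n))$. The function $h$ is subadditive, and

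$$2h(t)=h(2t)-\ln q_t .$$

By (H1), $-\ln q_t\le S+C$ for $t\le64n$, and $-\ln q_t\ge S-C$ for $n\le t\le64n$.

Let $h^*$ be the maximum of $h$ on $[0,128n]$. On the first half of this interval $h\le(h^*+S+C)/2$, and $h(64n)\le(S+C)/2$. Subadditivity gives $h^*\le S+C+h^*/2$, so $h^*\le2S+C$. Seven doublings now yield

$$h(m),\,h(n-m)\le(1+2^{-7})S+C,\qquad h(n)\ge(1-2^{-7})S-C .$$

Since $\frac14(1+3\cdot2^{-7})<0.26$, this proves (a).

(b) Let $M_t=R_t^4\sup p_t$. Cutting at the midpoint and using (H2) for one half gives $M_{2t}\le C\Lambda(1+AzM_t)$. As $z\Lambda$ is small, $M_t\le C\Lambda$ follows by induction on the scale.

Next let $\psi_t=E_t\exp(\omega_t^{(1)}/R_t)$ for $t\ge1$. Apply Hölder's inequality with exponent $1.4$ to $|p_t-p^0_{R^2}|$, and cut at the midpoint. By (H2),

$$\psi_t\le C+(Az)^{2/7}\big(C+\Lambda\psi_{t/2}^2\big)^{5/7}.$$

Since $z^2\Lambda^5$ is small, $\psi_t$ stays bounded.

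Two cuts now show that the increment over a given interval of duration $n2^{-j}\ge1$ exceeds $cy\,1.2^{-j}R_n$ with probability at most $C\Lambda^2\exp(-c'y(7/6)^j)$. On the last level the same bound holds for the maximal displacement, since the weight there has bounded density with respect to the free walk. Summing over all dyadic intervals proves the tail bound.

(c) Cut out the short interval. Between it and a time at distance $\tau$, cut out a stretch of duration at least $c\tau$. By (b) and (15), the position at that time has conditional probabilities at most $C\Lambda^5\tau^{-2}$. Now integrate $U\le g\iint V$.

(d) Compare the restrictions to distance $d$ and to distance $2d$. Cut out the window $[\theta-2d,\theta+2d]\cap[0,n]$. Inside it, the two weights differ only through pairs of times separated by more than a quarter of its length. By (H3) and (a), the difference has total weight at most $\Lambda^2Az(m)c_n$. Sum over $d=m,2m,4m,\dots$ ∎

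Every cut thus loses about $z^{-1/4}$, whereas a contact gains at least $z^{1/2}$. This margin is enough to show that a chain forgets its beginning.

**Lemma 2.** *Let $f$ depend on the path up to time $m$, and let $F$ depend on its positions from time $m'$ on, with $|f|,|F|\le1$. For every $K$ there is $K'$ such that, with $z=z(n)$,*

$$|\operatorname{Cov}_n(f,F)|\le C_{K,M}\,z^K\qquad\text{if } m\le z^{K'}m',\quad z^Mn\le m'\le n.\tag{16}$$

By time reversal the same holds at the other end of the chain.

*Proof.* We regard $F$ as a function of the positions during the last $n-m'$ units of time, so that it can also be evaluated on shorter chains. We prove (16) together with the weaker estimate

$$\big|E_n[f\,F(y+\omega)]-E_n[f]\,E_{n-m}[F]\big|\le z^{0.4},\tag{17}$$

for $z^Mn\le m\le z^2m'$, $m'\le n$ and $|y|\le zR_{m'}$. The case $f=1$, $y=0$ shows that $E_{n-m}F$ and $E_nF$ differ by at most $z^{0.4}$.

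*Step 1: (17) for lengths up to $m'/2$ implies (16).* Put $\gamma=z^{K+3}$. Choose times $t_1<\dots<t_{8K+1}=m'/2$ with $t_i=z^2\gamma^2t_{i+1}$, and take $K'$ so large that $m\le t_1$. Let $\varepsilon_i$ be the supremum of $|\operatorname{Cov}_{t_i}(f,F)|$ over all $|F|\le1$ depending on the positions in $[\gamma t_i,t_i]$.

Cut the chain of length $t_{i+1}$ at $t_i$. Across the cut, keep only the interaction between $[\gamma t_i,t_i]$ and the first $z^2\gamma t_{i+1}/2$ units of the second piece. By Lemma 1(c) the error is $O(z^K)$. By Chebyshev's inequality we may also assume, with the same error, that $|\omega_{t_i}|\le zR_{\gamma t_{i+1}/2}$.

Let $F$ depend on $[\gamma t_{i+1},t_{i+1}]$, and put $\varphi=E_{t_{i+1}-t_i}F$. Integrating out the second piece gives

$$E_{t_{i+1}}\big[(f-E_{t_i}f)(F-\varphi)\big]=E_{t_i}\big[(f-E_{t_i}f)\,\Phi\big]+O(z^K).$$

Here $\Phi$ depends only on the positions in $[\gamma t_i,t_i]$. Applying (17) to the second piece, with the retained interaction in the role of $f$, gives $|\Phi|\le C\Lambda z^{0.4}$.

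Replacing $F-\varphi$ by 1 shows in the same way that

$$|E_{t_{i+1}}f-E_{t_i}f|\le\Lambda\varepsilon_i+O(z^K).$$

Finally, $|E_{t_{i+1}}F-\varphi|\le Cz^{0.4}$ by (17). Together these give

$$\varepsilon_{i+1}\le C\Lambda z^{0.4}\varepsilon_i+Cz^K\le z^{1/8}\varepsilon_i+Cz^K .\tag{18}$$

Hence $\varepsilon_{8K+1}\le Cz^K$. A last cut at $m'/2$, after which we delete the interaction of $[0,\gamma m'/2]$ with the remainder, bounds the covariance in (16) by $C\Lambda z^K$. As $K$ is arbitrary, (16) follows.

*Step 2: (16) with $K=1$ implies (17).* We first study the effect of a shift. Let $F$ depend on times from $2\theta$ on. Restrict the interaction across $\theta$ to distance $z^{K'}\theta$, which costs $z^{0.45}$ by Lemma 1(d).

The first piece now enters only through its last few increments and its total displacement. By (16), reversed in time, we may replace this displacement by an independent variable of law $p_\theta$, with error $C\Lambda z$. By (H2),

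$$|E[F(y+\omega)]-E[F]|\le C|y|/R_\theta+Cz^{0.45}.$$

To prove (17), restrict the interaction across $m$ to distance $z^{K'}m$. By (16) for the second piece, we may replace $F$ by its mean under $P_{n-m}$, shifted by $y+\omega_m$.

The estimate just proved, with $\theta=(m'-m)/2$, removes the shift. The cost is $Cz^{0.45}$, because the mean of $|y+\omega_m|/R_\theta$ is at most $C\Lambda z$. Restoring the interaction across $m$ gives (17) with error $Cz^{0.45}\le z^{0.4}$.

*Step 3: induction.* For $n\le z$, (17) is trivial: then $y=0$, and the path is constant with probability $1-O(z)$. Fix the value of $M$ that Step 1 requires for $K=1$. Steps 1 and 2 extend (17), with this $M$, from lengths up to $n/2$ to length $n$. Step 2 then gives (17) for every $M$, and Step 1 gives (16) for every $K$. ∎

## 4 Bounds on the Kernels

The following lemma allows us to truncate the recursion.

**Lemma 3.** *Let $1\le t\le T/256$. For every diagram, every $p<\infty$ and every $b$,*

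$$\|k_X-k_X^0\|_{p,b}\le Cz^{1/5}.\tag{19}$$

*For diagrams with $N\ge2$ blocks,*

$$\|k_X\|_{1,0}\le Cz^{c\sqrt N},\tag{20}$$

*where $c>0$ is an absolute constant.*

*Proof.* We use scales $t\gg m_1\gg m_2$, where $\gg$ means that the ratio is a large power of $1/z$. An error is called *negligible* if these powers can be chosen to make its norm $\|\cdot\|_{1,0}$ of order $z^K$, for any prescribed $K$.

Cutting a block at its midpoint, Lemma 1(b) gives

$$P_t(\operatorname{diam}\omega>yR,\ \omega_t=x)\le C\Lambda^4R^{-4}e^{-cy}.$$

Every edge of $G$ in (8) other than a junction forces a contact. So all terms below are bounded pointwise by $z^{-C}R^{-4N}e^{-c\operatorname{diam}x/R}$. By interpolation, negligible errors are negligible in all norms with $p<\infty$.

We may also restrict all diameters to $Cz^{-\eta}R$. The relative starting points of the strands can then be treated as uniform random variables in a box of that size. Volumes and weights cost $z^{-C\eta}$, where $\eta>0$ is as small as we like.

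*Removing the factors $1/q_t$.* Let $J^{(m)}$ be a junction factor restricted to times within $m$ of the junction, and let $Q(m)$ be its mean. By Lemma 1(d),

$$0\le Q(m)/q_t-1\le z^{0.4}\qquad(m=m_1,m_2).$$

Let $\Phi$ be a product of other interaction factors and a bounded function of $x$. Suppose that each pair of times interacting in $\Phi$ has a member on another strand, or at distance at least $m_+\gg m$ from the junction. We claim that *in $J^{(m)}\Phi$ the factor $J^{(m)}$ may be replaced by $Q(m)$, with negligible error.*

Indeed, choose $m\ll m'\ll m_+$, and delete from $\Phi$ all interactions of times within $m'$ of the junction. On the same strand the error is negligible by Lemma 1(c). For another strand, averaging over its starting point bounds it by $Cgm't/R^4$, which is negligible as well. Now apply Lemma 2 to each of the two blocks in turn. This proves the claim.

At every junction write $J=J^{(m_1)}(1-U^{\rm out})$, so that

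$$f_e=\frac{J^{(m_1)}-Q(m_1)}{q_t}+\Big(\frac{Q(m_1)}{q_t}-1\Big)-\frac{J^{(m_1)}U^{\rm out}}{q_t}.\tag{21}$$

By the claim, every term of (8) containing the first summand is negligible. In the third summand we use $J^{(m_1)}\le J^{(m_2)}$ and apply the claim with $m_+=m_1$. This replaces $J^{(m_2)}/q_t$ by a number at most 2. Writing $U_e=U^{\rm out}$ for junctions, we obtain, up to a negligible error,

$$|k_X|\le C\sum_G\sum_{\mathcal E}z^{0.4|\mathcal E|}\Big\langle\prod_{e\in G\setminus\mathcal E}U_e\,;x\Big\rangle,\tag{22}$$

where $\mathcal E$ runs over the sets of junctions of $G$.

*Proof of (19).* The claim, applied to a single junction, also gives $p_{2\tau}\le2p_\tau*p_\tau$ up to a negligible error. By (H2) and Lemma 1(b), $p_\tau*p_\tau\le C(1+z\Lambda)R_\tau^{-4}$. Thus, for $m_2\le\tau\le t$, we have $p_\tau\le CR_\tau^{-4}$ outside a set of probability $O(z^K)$. Here $K$ may be chosen after $m_2$.

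Consider one edge $e$. Delete from $U_e$ all times within $m_2$ of an end of their block, with negligible error as before. Bound what remains by $g\iint V$.

For two interacting times, let $d\ge d'\ge m_2$ be their distances from the nearest ends of their blocks. Cut the block belonging to $d$ at the interacting time. Outside the exceptional sets, its two parts contribute at most $C\Lambda R_d^{-4}R^{-4}$. Summing over the position of the contact leaves the endpoint law of the other block.

The exceptional sets for the two parts contribute negligibly. They have probability $O(z^K)$, while a stretch of duration $m_2$ in the other block bounds the contact density by a fixed power of $1/z$. The exceptional sets for whole blocks are discarded beforehand, using $U_e\le1$. Therefore, up to a negligible error, (15) gives

$$\langle U_e;x\rangle\le C\Lambda R^{-4N}\int_{m_2}^t\frac{g\,\tau}{R_\tau^4}\,d\tau\le Cz^{0.23}R^{-4N}.\tag{23}$$

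Each term of (22) with $N\ge2$ contains a factor $U_e$ or a factor $z^{0.4}$. This proves (19) for $N\ge2$.

For the single block, $p_t$ equals $p_{t/2}*p_{t/2}$ plus a marginal of the junction kernel. The convolution differs from the free one by at most $Cz\Lambda R^{-4}$ pointwise. The variances differ by $O(z^{1/5})R^2$, by the bound on the junction kernel. This gives (19) for $t\ge2$, and for $t<2$ it is immediate.

*Proof of (20).* The graph $G$ has at least $N-1$ edges. So at least $n=(N-1)/3$ of them lie in one of three classes.

If they lie in $\mathcal E$, we gain $z^{0.4n}$.

If they are junctions outside $\mathcal E$, half of them involve disjoint blocks. These are independent, and each gains $z^{1/5}$ by (23).

Otherwise they are not junctions. Number the blocks strand by strand. The $n$ edges have at least $\sqrt n$ distinct upper ends or at least $\sqrt n$ distinct lower ends. Reversing the order if necessary, assume the former. Select half of these upper ends, no two consecutive, and retain one edge for each.

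Remove the retained edges starting from the highest. For an edge with upper end $j$, average over block $j-1$, or over the starting point if $j$ begins a strand. No lower retained edge depends on this variable. By Lemma 1(b) and (15), each removal gains $C\Lambda z^{1/2}\le Cz^{0.24}$. This proves (20). ∎

## 5 The Renormalization Group Flow

Fix an order $\nu\ge2$. Choose $N_0>\nu+1$ so large that, by (12), (13) and Lemma 3, clusters with more than $N_0$ blocks contribute $O(z^{\nu+1})$ to (11) in the norm $\|\cdot\|_{1,3}$.

Let $\mathcal F$ be the map on kernels with at most $N_0$ blocks obtained by discarding those clusters. The constants $Z$ and $\zeta$ are determined by the mass conditions. The same formula defines $\mathcal F$ in the continuum, with integrals for sums and Gaussians for free kernels.

Linearize $\mathcal F$ at $k^0$, so that one cluster $B$ is perturbed and all other sub-blocks are free. The parent diagram of $B$ has fewer blocks than $B$, or as many blocks and fewer strands, or it is a copy of $B$. The linearized map is therefore triangular. We call its diagonal part $D$.

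Its off-diagonal parts are bounded in $\|\cdot\|_{1,3}$. Indeed, each endpoint outside $B$ can be summed against a free kernel, and the remaining free kernels can be bounded pointwise.

We call a perturbation $\rho$ *normalized* if its junction and pair components have mass zero, and its single block component has vanishing moments up to second order.

**Lemma 4.** *The map $D$ preserves normalized perturbations, and on them*

$$\|D\rho\|_{1,3}\le CL^{-1/2}\|\rho\|_{1,3},$$

*with $C$ independent of $L$. In the continuum, for any fixed $L$, its powers decay exponentially in every $L^p$ norm with $p<\infty$ and weight $e^{\lambda\operatorname{diam}x}$, $\lambda>0$.*

*Proof.* The map $D$ sums over the placements of the sub-blocks in their parents, and attaches free legs to both ends of each strand. A strand of one block has $L$ placements. A strand of two blocks must straddle a junction and has one placement. Longer strands have none.

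Passing from $R$ to $\sqrt LR$ gives a factor $L^{-2(s-1)}$. If $s_1$ strands consist of one block, the norm is thus at most $CL^{s_1-2(s-1)}$. This is at most $C/L$ except for the pair, the junction and the single block.

For the pair and the junction the exponent is 0. Move the inner ends of all legs to a common point. The result vanishes, since the mass is zero. Moving the end of a leg of $j$ free blocks changes the weighted norm by at most $C(1+j)^{-1/2}\|\rho\|_{1,3}$, by the gradient bound for the free kernel. Averaging over placements gives $CL^{-1/2}$.

For the single block, $D\rho$ is $L$ times the convolution of $\rho$ with $L-1$ free blocks. A Taylor expansion with third order remainder gives $CL\cdot L^{-3/2}$. In all three cases the normalization conditions are clearly preserved.

In the continuum the same argument works in $L^1$ with exponential weight. We next show that the weighted supremum norm is at most $C\ln L$. For the single block the Taylor estimate holds pointwise.

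For the other diagrams, bound the longer leg of each one-block strand, and both legs of each two-block strand, by $CL^{-2}$ times a Gaussian factor. These $N$ factors cancel the normalization $L^{2N}$. Let $j_1\le\dots\le j_s$ be the lengths of the remaining legs, with length zero for two-block strands. The first leg absorbs the integration over translations, and every other one contributes $C(1+j_i)^{-2}$. The sum over placements is at most $C\ln L$.

Compose $D$ with a fixed projection onto the normalized perturbations. Riesz–Thorin interpolation then bounds its $L^p$ norm by $CL^{-1/(2p)}\ln L$. Since the map $D$ for $L^n$ is the $n$-th power of that for $L$, the lemma follows. ∎

Let $\mathcal S$ be the following class of continuum kernels. A kernel $k$ belongs to $\mathcal S$ if $k$ and all $(x\cdot\nabla)^jk$ lie in all the weighted spaces of Lemma 4, and are Hölder continuous in $L^1$ under shifts of the endpoints. By Hölder's inequality, the products and integrations in (11) preserve $\mathcal S$.

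The inverse $(1-D)^{-1}=\sum_nD^n$ also preserves the normalized elements of $\mathcal S$. The operator $x\cdot\nabla$ commutes with $D^n$ up to terms in which the legs are differentiated with respect to their variance, and these obey the same estimates. Hölder constants grow at most exponentially in $n$. Interpolating with the exponential decay makes the series converge with a smaller Hölder exponent.

**Lemma 5.** *There are unique formal series*

$$\kappa(u)=\kappa_0+\sum_{j\ge1}\kappa_ju^j,\qquad \Theta(u)=u+O(u^2),\qquad \varrho(u)=\sqrt L+O(u),$$

*with $\kappa_0$ the free family and $\kappa_j\in\mathcal S$ rotation invariant, such that $\kappa(u)$ has the masses and covariance listed in sec. 2, with $R=1$, and*

$$\mathcal F(\kappa(u))=\kappa(\Theta(u))\ \text{dilated by }\varrho(u).\tag{24}$$

*Up to order $\nu$ they can be computed as follows. Take Brownian motion with a smooth, isotropic, compactly supported $V$ of integral 1. Expand in $g$, eliminate $g$ in favor of $u_t$, and let $t=L^n\to\infty$ in each coefficient.*

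*Proof.* At order $j$ of (24), $\kappa_j$ appears only through the triangular linear map. All terms built from lower orders lie in $\mathcal S$. We treat the diagrams in order of decreasing $N$, and then of decreasing $s$.

At first order the components with $N\ge3$ vanish. The pair component is the limit of $D^n$ applied to any kernel of mass $-1$. This limit exists and is unique by Lemma 4.

Every other component solves an equation $(1-D)\kappa=\text{source}$. The coefficient of $\Theta$ is fixed by making the pair source have mass zero. The coefficients of $\zeta$, $Z$ and $\varrho$ are fixed by normalizing the junction and single block sources. Inverting $1-D$ gives existence and uniqueness.

For the last statement, the coefficients of the expansion in $g$ lie in $\mathcal S$ at $t=1$. They satisfy the truncated recursion to the required order, because $k_X=O(g^{N-1})$. Subtract $\kappa(u_t)$, dilated by $R_t$.

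Each coefficient of the difference is normalized. It obeys a triangular linear recursion with diagonal $D$. Every source term contains a lower coefficient of the difference, multiplied by factors growing polynomially in $n$. By Lemma 4 and induction on the order, all coefficients decay exponentially in $n$. ∎

We need the lowest order explicitly. The Gaussian return density is $(2\pi\tau)^{-2}=\beta/(4\tau^2)$. Up to terms $O(g)$ that are bounded in $t$, first order perturbation theory gives

$$\ln q_t=-\frac{\beta g}4\iint_{[1,t]^2}\frac{d\tau\,d\tau'}{(\tau+\tau')^2}=-\frac{\beta g}{4}\ln t,$$

$$\frac{R_t^2}{t}=1+\frac{\beta g}{4t}\int_1^t\frac{t-\tau}{\tau}\,d\tau=1+\frac{\beta g}4\ln t .$$

For the pair, let $I_x=\iint V(x+\omega_\tau-\omega'_{\tau'})$. Then $\int I_x\,dx=t^2$ for any two paths. The two time differences in $I_x^2$ can each have either sign, so $\int EI_x^2\,dx=\beta t^2\ln t+O(t^2)$. Therefore

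$$R_t^4u_t=gt^2-\tfrac12g^2\big(\beta t^2\ln t+O(t^2)\big)+\dots,\qquad u_t=g-g^2\big(\beta\ln t+O(1)\big)+\dots\tag{25}$$

We now return to the lattice. Define $\hat k(u,R)$ from $\kappa(u)$, truncated at order $\nu$, as follows. Replace $\kappa_0$ by $k^0$. Dilate the other coefficients by $R$, and average each endpoint over a unit cell, which preserves masses. Correct the second moments of the single block terms by small multiples of $R^2\partial_\tau p^0_\tau$, taken at $\tau=R^2$.

Hölder continuity and the local limit theorem bound all discretization errors by $CR^{-\delta}$, for some $\delta>0$. These errors carry a factor $u$, because $k^0$ solves the lattice recursion exactly. Hence

$$\mathcal F(\hat k(u,R))=\hat k(\Theta(u),\varrho(u)R)+O(u^{\nu+1}+uR^{-\delta}),\tag{26}$$

with the series truncated at order $\nu$.

The remainder $\rho_t=k-\hat k(u_t,R_t)$ is normalized. It is bounded in all norms with $p<\infty$, by Lemma 3. Consider $\mathcal F(k)-\mathcal F(\hat k)$. Apart from the linear part, every term contains $\rho_t$ and a further factor of size $O(z^{1/5})$. By (12) and (13), these terms are $O(z^{1/5}\|\rho_t\|_{1,3}^{1-\eta})$.

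The new values $u_{Lt}$ and $R_{Lt}$ are read off from the pair and the single block. At linear order, adjusting them subtracts multiples of $\kappa_1$ and of $\partial k^0/\partial R$. This preserves the triangular structure and its diagonal, since $D$ preserves normalization.

Choose $L\ge512$ to be a power of 2 so large that Lemma 4 gives a contraction factor $1/4$. Let $\Delta(t)$ be a weighted sum of the norms $\|\cdot\|_{1,3}$ of the components of $\rho_t$, with weights making the off-diagonal parts small. Then

$$\Delta(Lt)\le\tfrac12\Delta(t)+Cz^{1/5}\Delta(t)^{1-\eta}+Cz^{\nu+1}+C_0\,zR_t^{-\delta}.\tag{27}$$

Here and below $C_0$ denotes constants independent of $A$. Take $\eta=1/(5\nu+5)$. By Young's inequality the second term is at most $\frac14\Delta(t)+Cz^{\nu+1}$.

**Closing the induction.** Take $\nu=2$. On any fixed range $t\le T_0$, the weight in (3) is $1+O(g)$. The three numbers in (H1) therefore tend to 1 there as $g\to0$. Similarly (H2) and (H3) hold for $t\le L$ if $A\ge C_0$, and $\Delta(t)\le C_0g$ for $1\le t\le L$.

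Suppose the hypotheses hold up to $T\ge L$, and let $Lt\le2T$. Then Lemma 3 applies at length $t$. Iterating (27), and decreasing $\delta$ if necessary, gives

$$\Delta(Lt)\le Cz^3+C_0\,g\,t^{-\delta}.\tag{28}$$

Reading off the masses and the variance, and using (25), we find

$$\begin{aligned}u_{Lt}&=u_t-\beta\ln L\;u_t^2+O(z^3+gt^{-\delta}),\\ \ln(q_{Lt}/q_t)&=-\tfrac14\beta\ln L\;u_t+O(z^2+gt^{-\delta}),\\ \ln\big(R_{Lt}^2/(LR_t^2)\big)&=\tfrac14\beta\ln L\;u_t+O(z^2+gt^{-\delta}).\end{aligned}\tag{29}$$

The constants multiplying $gt^{-\delta}$ do not depend on $A$. Sum these relations along a geometric sequence starting in $(T_0/L,T_0]$. The sum of $z^2$ is $O(g)$. The sum of $(g/z)^2t^{-\delta}$ is arbitrarily small if $T_0$ is large.

It follows that $1/u_t=1/g+\beta\ln t$ up to an arbitrarily small relative error. Likewise $q_t^4/u_t$ and $u_t(R_t^2/t)^4$ change by factors arbitrarily close to 1. This proves (H1) up to $2T$.

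By (28), $\|k-k^0\|_{1,3}\le C_0z$ for all retained kernels, when $g$ is small. This gives the first part of (H2) with $A\ge C_0$. The second part follows from (11) for chains of $L$ and $L/2$ blocks, whose variances are $LR_t^2$ and $LR_t^2/2$ up to factors $1+O(z^{1/5})$.

For (H3), apply (9) to a chain of $L$ blocks, once with all edges and once with junctions only. Both masses differ from 1 by at most $C_0z$: the linear terms are bounded by $C_0z$, and the others are $o(z)$ by (12), (13) and Lemma 3. The weight described in (H3) lies between these two weights.

We choose the constants in the order $N_0,L,A,T_0,g$. The hypotheses then hold for all $T$.

**Higher orders.** Keep this $g$ and let $\nu$ be arbitrary. Choose $N_0$ and $L$ accordingly. Lemma 3 now holds at all large lengths, so we can start (27) at a length where $z$ is as small as required. Since $z$ varies slowly, we obtain

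$$\Delta(t)=O\big((\ln t)^{-\nu-1}\big),\qquad u_t\sim\frac1{\beta\ln t}.\tag{30}$$

No further restriction on $g$ is needed.

## 6 Integration of the Flow

Insert (30) into (11), with $m=2$ or $3$ sub-blocks in place of $L$. We obtain asymptotic power series in $u_t$, to every order, for

$$u_{mt},\qquad R_{mt}^2/(mR_t^2),\qquad q_{mt}/q_t .\tag{31}$$

They are computed from the continuum series of Lemma 5. Hence they do not depend on the walk, on $V$ or on $g$. By uniqueness of asymptotic expansions, they do not depend on $N_0$ or $L$ either.

Let $\Theta_2(u)=u-\beta\ln2\;u^2+\dots$ be the series for $u_{2t}$. The equation $\Psi(\Theta_2(u))=\Psi(u)+\ln2$ has a unique formal solution

$$\Psi(u)=\frac1{\beta u}+\Psi_0\ln u+\sum_{j\ge1}\Psi_ju^j .$$

Indeed, $\Psi_0$ enters at order $u$ with coefficient $-\beta\ln2$, and $\Psi_j$ enters at order $u^{j+1}$ with coefficient $-j\beta\ln2$.

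In the same way we find formal series

$$\Psi_R=-\tfrac14\ln u+O(u),\qquad \Psi_q=\tfrac14\ln u+O(u),$$

whose increments under $\Theta_2$ are the logarithms of the other two series (31) for $m=2$.

Truncate these series at a high order and consider

$$\Psi(u_t)-\ln t,\qquad\ln(R_t^2/t)-\Psi_R(u_t),\qquad\ln q_t-\Psi_q(u_t).\tag{32}$$

Under $t\to2t$, each changes by an arbitrarily high power of $1/\ln t$. So each approaches a function of $\ln t$ with period $\ln2$, with an error of arbitrarily high order. The limit is independent of the truncation. It is continuous, because the convergence is uniform.

Under $t\to3t$, the change in each expression (32) tends to a constant, by (31). This constant must vanish, since the limit function is bounded. A continuous function with periods $\ln2$ and $\ln3$ is constant. Thus, to all orders,

$$\Psi(u_t)=\ln(t/a),\qquad\ln(R_t^2/t)=\Psi_R(u_t)+\text{const},\qquad\ln q_t=\Psi_q(u_t)+\text{const}.$$

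It remains to pass from $q_t$ to $c_t$. Let $\mu=\lim c_t^{1/t}$, which exists by submultiplicativity. Iterating $c_t^2=c_{2t}/q_t$ gives

$$\ln(c_t/\mu^t)=-\sum_{j\ge0}2^{-j-1}\ln q_{2^jt}.\tag{33}$$

Terms with $j>\sqrt{\ln t}$ are smaller than any power of $u_t$. For the others, expand $u_{2^jt}$ in powers of $u_t$. The coefficients and remainders grow only polynomially in $j$. Therefore $\ln(c_t/\mu^t)$ equals $-\frac14\ln u_t$, plus a constant, plus a universal series in $u_t$.

Inverting $\Psi(u)=\ell$ expresses $\beta\ell u$ as a series in $1/\ell$. Its $j$-th coefficient is a polynomial of degree at most $j$ in $\ln\ell$. Substitution gives (4) and (5), with the same $a$.

Finally, $\sigma_0$ and $\sigma_1$ are universal series in $u_t$, and $\sigma_0=\beta u_t/4+\dots$ can be inverted. This completes the proof of the theorem. ∎

By Lemma 5, the numerical values of the coefficients are a matter of formal perturbation theory. To two loops they are given in [2] and reproduced in [3]. In terms of a minimally subtracted coupling $z_R$,

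$$\frac{dz_R}{d\ln t}=-4z_R^2+17z_R^3+\dots,$$

$$\frac{d\ln(R_t^2/t)}{d\ln t}=z_R+\tfrac72z_R^2+\dots,\qquad\frac{d\ln(c_t/\mu^t)}{d\ln t}=z_R-5z_R^2+\dots$$

We have not recomputed these numbers. To use them we rely on the standard fact that different regularizations of perturbation theory are related by a formal change of coupling [13].

Such a change, with the one-loop normalization fixed, leaves both the coefficient 17 and the difference $\frac72+5=\frac{17}2$ invariant. These two invariants give (7). They also give the coefficient $-17/64$ of $\ln\ell$ in $A_1$ and $B_1$, and the difference $A_1-B_1=-17/32$. A rescaling of $a$ shifts $A_1$ and $B_1$ by the same constant, so $a$ can be normalized to yield (1) and (2).

## 7 Discussion

For weak repulsion, the asymptotic laws at fixed length are thus described to every logarithmic order by perturbation theory and four constants $\mu,a,r,c$. Any two models of our class agree, after rescaling of length and amplitudes, to better than any power of $1/\ln t$. Eq. (30) contains more than we have used. It gives complete expansions for the second virial coefficient and, in total variation, for the law of the endpoint.

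In particular, the different values of $a$ found for different observables in [3,5] have no asymptotic counterpart in these models. Differences at finite length are to be expected, since the terms omitted from (1) and (2) are smaller than those kept by only about one power of the logarithm.

Our result does not cover the strictly self-avoiding nearest neighbor walk simulated in those papers, because the induction must start at small coupling. We have not estimated the admissible range of $g$, nor the growth of the coefficients with the order. The theorem therefore does not justify any particular resummation at $N\le4000$.

Beyond the behavior of the free walk, the proof uses repulsiveness and the fact that a cut costs less than a contact gains. It would be interesting to know whether a similar argument applies to $\theta$ polymers in three dimensions, where the two-body attraction invalidates the cutting inequality in its present form.
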